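\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cR}{\mathcal R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Hypoellipticity on Tubes]
{Hypoellipticity and the Edge-of-the-Wedge Theorem\\[8pt]
for the Inhomogeneous CR Equations on Tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{intro}
The Lewy extension theorem and the edge-of-the-wedge theorem can both be read
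as regularity theorems for the homogeneous Cauchy--Riemann equations. Eastwood
and Graham \cite{eg1,eg2} brought them together for CR functions on a wedge
in a CR manifold, and found that the outcome depends on the direction of the
wedge. On tube manifolds the homogeneous problem has a complete answer, the
microlocal Bochner theorem of Baouendi and Treves \cite{bt}. The problem for
the inhomogeneous equations is that of hypoellipticity. Its study on tubes was
begun by Treves \cite{t1} in 1976, and the expected answer was disproved by
Maire \cite{m} in 1980. As far as we know, no necessary and sufficient
condition has been found since, even for real-analytic tubes. In this article
we give one, valid in every dimension and codimension. The same condition
decides when the edge-of-the-wedge theorem holds for the inhomogeneous
equations, and it also characterizes hypoellipticity for all smooth locally
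integrable structures of corank one.

Let $\phi$ map a neighborhood of the origin in $\R^n$ to $\R^m$. The
{\em tube structure\/} defined by $\phi$ is the system of vector fields
\begin{equation}\label{L}
L_j=\frac{\pa}{\pa t_j}-i\sum_{l=1}^m\frac{\pa\phi_l}{\pa t_j}(t)
\frac{\pa}{\pa x_l},\qquad j=1,\dots,n,
\end{equation}
on $\R^n_t\times\R^m_x$, which annihilate $Z=x+i\phi(t)$. If $\phi$ is an
embedding, then $Z$ is an embedding onto a generic submanifold of $\C^m$ whose
tangential Cauchy--Riemann operator is $L=(L_1,\dots,L_n)$. Write $G^s$ for
the Gevrey class of order $s$ when $1<s<\infty$, set $G^\infty=C^\infty$, and
let $\WF_s$ be the corresponding wave-front set. Covectors are written
$(\tau,\xi)$, dual to $(t,x)$. The theorem of Baouendi and Treves says that
all solutions of $Lu=0$ are microlocally analytic at $\xi_0$ over $t=0$ exactly
when $\xi_0\cdot\phi$ does not have a local minimum at~$0$. In other words, it
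must be possible to descend. We shall see that for $Lu=f$ it also matters how
far one has to climb first.

Let $g$ be a continuous real function on a set $S\subset\R^n$, let $t\in S$,
and let $\e>0$. By the {\em height of the pass\/} $H(g,S;t,\e)$ we mean the
infimum of the numbers $h>0$ for which there is a path in $S$ that starts at
$t$, stays in $\{g<g(t)+h\}$, and ends in $\{g\leq g(t)-\e\}$. If there is no
such path the height is $\infty$. Let $B_r$ be the open ball of radius $r$
about the origin of $\R^n$. For $\xi_0\in\R^m\setminus\{0\}$ set
\begin{equation}\label{kappa}
\kappa(r)=\lim_{\delta\to0}\ \sup\left\{\frac{H(\xi\cdot\phi,B_r;t,\e)}{\e}:
|t|<\delta,\ |\xi-\xi_0|<\delta,\ 0<\e<\delta\right\}.
\end{equation}
We say that the {\em pass condition\/} holds at $(0,\xi_0)$ if
$\kappa(r)<\infty$ for every small $r>0$. Thus one must be able to descend by
$\e$, within distance $r$, while climbing at most a constant multiple of~$\e$.
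The condition at $(t_0,\xi_0)$ is defined by translation.

\begin{theorem}\label{main}
Let $\phi$ be real-analytic, let $\xi_0\neq0$, and let $1<s\leq\infty$. The
following are equivalent.
\begin{enumerate}
\item Every distribution $u$ near the origin with $Lu\in G^s$ satisfies
$(0,0;0,\xi_0)\notin\WF_s(u)$.
\item The pass condition holds at $(0,\xi_0)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{hypo}
Let $\phi:\Omega\to\R^m$ be real-analytic. Then $L$ is hypoelliptic in
$\Omega\times\R^m$ if and only if the pass condition holds at every point of
$\Omega\times(\R^m\setminus\{0\})$. This is also equivalent to
$G^s$-hypoellipticity for any one $s\in(1,\infty)$. If $\Omega$ is the unit
ball, the polynomial maps $\phi$ of a given degree for which $L$ is
hypoelliptic form an effectively computable semialgebraic set.
\end{corollary}

We turn to wedges. Let $\Gamma\subset\R^n$ be a finite union of open round
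convex cones whose closures meet only at the origin. Then $W=\Gamma\times\R^m$
is a union of wedges with the maximally real edge $E=\{0\}\times\R^m$. A pair
of opposite cones gives a two-sided wedge. A function on $W$ will be called
$G^s$ {\em up to the edge\/} if its derivatives satisfy the bounds of class
$G^s$ uniformly on the part of $W$ near the origin. Define $\kappa_E(r)$ by
(\ref{kappa}), but with $t=0$ and with $B_r$ replaced by
$(\Gamma\cup\{0\})\cap B_r$.

\begin{theorem}\label{edge}
Let $\phi$ be real-analytic, let $\xi_0\neq0$, and let $1<s\leq\infty$. The
following are equivalent.
\begin{enumerate}
\item If $u$ is continuous on $W\cup E$ near the origin and $Lu$ is $G^s$ up
to the edge, then $(0,\xi_0)\notin\WF_s(u|_E)$.
\item $\kappa_E(r)<\infty$ for every small $r>0$.
\end{enumerate}
\end{theorem}

The following examples are hypersurfaces $\{\Im w=\psi(\Im z)\}$ in
$\C^{n+1}$, so that $\phi(t)=(t,\psi(t))$. We write $\xi=(\xi',\xi'')$
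accordingly.

\begin{example}\label{null}
Suppose that $\psi=q+O(|t|^3)$ with $q$ an indefinite quadratic form, and that
$\Gamma$ is a two-sided cone containing a null vector of~$q$. This is the
hypothesis of the main theorem of~\cite{eg1}. Then $q$ takes both signs
on~$\Gamma$. If $\xi_0'\neq0$, choose a ray in $\Gamma$ on which
$\xi_0'\cdot t<0$. If $\xi_0'=0$, choose a line on which $\xi_0''q<0$, and
follow a half of it on which $\xi'\cdot t\leq0$. In either case
$\xi\cdot\phi$ decreases along the ray for $\xi$ near~$\xi_0$. Hence
$\kappa_E=0$, and $u|_E$ is smooth whenever $Lu$ is smooth up to the edge.
\end{example}

\begin{example}\label{edgefails}
Let $\psi=(t_2^2-t_1^3)^2-t_1^7$, and let $\Gamma$ be any two-sided cone about
the $t_1$-axis. Each $\xi\cdot\phi$ with $\xi\neq0$ is negative along a ray in
$\Gamma$ or along the arc $t_2=t_1^{3/2}$. Applying \cite{bt} to the tubes
over these arcs shows that CR functions on $W$, continuous across $E$, are
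real-analytic on~$E$. Now take $\xi=(a,0,1)$ with $a>0$ small. Then
$\xi\cdot\phi\geq-a^{6/5}$ for $t_1\leq a^{1/6}$, while
$\xi\cdot\phi>a^{7/6}/3$ on the line $t_1=a^{1/6}/2$. To descend by
$2a^{6/5}$ one must climb at least $a^{7/6}/3$, so $\kappa_E=\infty$. The
edge-of-the-wedge theorem therefore holds on this wedge for the homogeneous
equations and fails for the inhomogeneous ones.
\end{example}

\begin{example}\label{maire}
Maire's example, written as a hypersurface, is $\psi=t_1^3+t_1^4t_2$. No
function $\xi\cdot\phi$ with $\xi\neq0$ has a local extremum, so CR functions
extend holomorphically to both sides at every point. For $\xi=(-3a^2,0,1)$,
$$\xi\cdot\phi(t)-\xi\cdot\phi(a,0)=(t_1-a)^2(t_1+2a)+t_1^4t_2.$$
If $|t_2|<1$ and $a>0$ is small, this is at least $-16a^4$ for
$0\leq t_1\leq2a$, and at least $2a^3$ on the lines $t_1=0$ and $t_1=2a$. So
$\kappa=\infty$, and $L$ is not $G^s$-hypoelliptic for any $s\in(1,\infty]$.
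\end{example}

\begin{example}\label{loss}
Let $\psi=t_1^3(1+t_2)$. We show in \S\ref{example} that $L$ is hypoelliptic
near the origin, but that for every $N$ there is a continuous germ $u$ with
$Lu\in C^N$ and $u\notin C^1$. Hypoellipticity of this polynomial hypersurface
in $\C^3$ therefore cannot come from an estimate with a fixed loss of
derivatives.
\end{example}

Our last theorem requires neither analyticity nor translation invariance.
Every locally integrable structure of corank one has local coordinates in
which it is spanned by
\begin{equation}\label{L1}
L_j=\frac{\pa}{\pa t_j}-\frac{\pa_{t_j}Z}{\pa_xZ}\,\frac{\pa}{\pa x},
\qquad Z=x+i\phi(x,t),
\end{equation}
where $x\in\R$ and $\phi$ is smooth and real with $\phi(0)=\pa_x\phi(0)=0$;
see \cite{t2}.

\begin{theorem}\label{corankone}
For the system {\rm(\ref{L1})} the following are equivalent.
\begin{enumerate}
\item Every distribution $u$ near the origin for which $Lu$ is smooth is
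itself smooth near the origin.
\item For both signs and every small $r>0$, the ratio
$\e^{-1}H(\pm\phi(x,\cdot),B_r;t,\e)$ is bounded for $(x,t,\e)$ near~$0$.
\end{enumerate}
\end{theorem}

Treves \cite{t1} showed that for tubes the absence of local extrema is
necessary for hypoellipticity. Maire \cite{m} showed that it is sufficient
when $m=1$ and $\phi$ is real-analytic, and that it is not when $m=2$.
Journ\'e and Tr\'epreau \cite{jt} showed that even for $m=1$ it does not imply
subellipticity. The sufficient conditions of Maire and of Derridj and Helffer
\cite{dh} call for paths along which $\xi\cdot\phi$ descends from the start.
They force $\kappa=0$ and do not cover Example~\ref{loss}. Gevrey regularity
for such systems is studied in~\cite{cc}. For the homogeneous equations on an
arbitrary embedded CR manifold, Nacinovich and Porten \cite{np} proved that
smoothness of all solutions is equivalent to holomorphic extension.

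To prove sufficiency we integrate a partial Fourier transform along a path, as
in \cite{t1,m}. At frequency $\lambda$ we descend only by a multiple of
$\lambda^{-1}\log\lambda$. The climb then costs a power of $\lambda$, which a
smooth right-hand side can absorb. A cutoff in $x$ cannot absorb it, and this
is the main difficulty. We meet it with a solution of the homogeneous
equations that decays in $x$ faster than a Gaussian, together with a
\L ojasiewicz inequality for~$\kappa$. Phases of higher order were used in the
FBI transform by Berhanu and Hounie~\cite{bh}. To prove necessity we sum
truncated exponentials trapped behind high passes, a device that goes back to
\cite{t1,m}. Heights of passes play a similar role in the spectral theory of
diffusions~\cite{hks}. We do not settle the problem for CR manifolds that are
not tubes, nor for all non-analytic tubes with $m>1$; see
Remark~\ref{smoothtubes}.

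The letter $K$ denotes constants that may change from line to line.

\section{Mountain Passes}\label{passes}
Let $S$ be either $\R^n$ or $\Gamma\cup\{0\}$, and put $S_r=S\cap B_r$ for
$r\leq1$. There is a constant $Q\geq1$, independent of $r$, such that any two
points of $S_r$ are joined in $S_r$ by a polygonal path of length at most $Q$
times their distance. Indeed, one can use a segment, or two segments meeting
at the origin. In the first two lemmas $g$ is a $C^1$ function on $B_r$ with
$|dg|\leq\Lambda$.

\begin{lemma}\label{short}
Suppose that $0<\e<1$ and $H(g,S_r;t,\e)<h$. Then there is a polygonal path in
$S_r$ from $t$ to a point of $\{g\leq g(t)-\e\}$ which stays in
$\{g<g(t)+h+2Q\Lambda\e\}$ and has length at most $K\e^{-n}$. Here $K$ depends
only on $n$ and~$Q$.
\end{lemma}
\begin{proof}
Take a path as in the definition of $H$, and tile $\R^n$ by closed cubes of
diameter~$\e$. At most $K\e^{-n}$ of them meet the path. Since the path is
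connected, its endpoints are linked by a chain of such cubes, without
repetitions, in which consecutive cubes touch. Choose a point of the path in
each cube of the chain, and add the two endpoints. Consecutive points are at
distance at most $2\e$, so they can be joined in $S_r$ by paths of length at
most~$2Q\e$. On each of these $g$ varies by at most $2Q\Lambda\e$.
\end{proof}

\begin{lemma}\label{cutoff}
Suppose that $H(g,S_r;t,\e)\geq w>0$. Then there is
$\theta\in C^\infty(\R^n)$ with $0\leq\theta\leq1$ and $\theta(t)=1$ such that
\begin{equation}\label{valley}
\begin{array}{ll}
g>g(t)-\e&\mbox{on }S_r\cap\supp\theta,\\[3pt]
g>g(t)+w/2&\mbox{on }S_r\cap\supp d\theta,
\end{array}
\end{equation}
and $|\pa^\alpha\theta|\leq K_\alpha w^{-|\alpha|}$. If $1<s<\infty$ and
$w=\lambda^{1/s-1}$ with $\lambda\geq1$, we may arrange instead that
\begin{equation}\label{gevreycutoff}
|\pa^\alpha\theta|\leq K^{|\alpha|}\max(\lambda,|\alpha|^s)^{|\alpha|}.
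\end{equation}
The constants depend only on $n,Q,\Lambda,s$.
\end{lemma}
\begin{proof}
Let $V$ be the path component of $t$ in $S_r\cap\{g<g(t)+w\}$. By hypothesis
$g>g(t)-\e$ on~$V$. Put $Y=V\cap\{g\leq g(t)+w/2\}$ and $d=w/(8Q\Lambda)$. A
point of $S_r$ within $3d$ of $Y$ is joined to $Y$ by a path in $S_r$ on which
$g$ varies by less than $w/2$, so it lies in~$V$. Let $\theta$ be the
convolution of the characteristic function of the $2d$-neighborhood of $Y$
with a smooth probability density supported in~$B_{d/2}$. Then $\theta=1$ near
$Y$ and $S_r\cap\supp\theta\subset V$, which gives (\ref{valley}). A rescaled
fixed density gives the first bound.

For (\ref{gevreycutoff}) we use the construction of \cite[Theorem~1.3.5]{h}.
Let $\omega$ be the infinite convolution of the uniform densities on centered
intervals of lengths $d_l=b/\max(\lambda,l^s)$, $l\geq1$. Then
$\|\omega^{(j)}\|_{L^1}\leq2^j/(d_1\cdots d_j)$, and
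$\sum d_l\leq Kb\lambda^{1/s-1}=Kbw$. For a small fixed $b$ the density
$\omega(t_1)\cdots\omega(t_n)$ is supported in $B_{d/2}$ and gives
(\ref{gevreycutoff}).
\end{proof}

\begin{lemma}\label{loj}
Let $\phi$ be real-analytic. If $\kappa(r)<\infty$ for all small $r$, then
there is $N$ such that $\kappa(r)\leq r^{-N}$ for all small~$r$. The same is
true of $\kappa_E$.
\end{lemma}
\begin{proof}
The restriction of $\phi$ to a small closed cube is definable in the structure
$\R_{\rm an}$. This structure is o-minimal and polynomially bounded; in
particular, a definable real function on $(0,r_0)$ is $O(r^{-N})$ at $0$ for
some~$N$ (see~\cite{dm}). The sets
$$\{t'\in S_r:\xi\cdot\phi(t')<\xi\cdot\phi(t)+h\}$$
form a definable family with parameters $(r,t,\xi,h)$. Their connected
components are path connected. By cell decomposition, the relation that two
points lie in the same component of a member of the family is definable
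\cite{d}. Hence $H(\xi\cdot\phi,S_r;t,\e)$ is a definable function of
$(r,t,\xi,\e)$ with values in $[0,\infty]$. It follows that $\kappa$ and
$\kappa_E$ are definable.
\end{proof}

\section{Localization}\label{local}
The first lemma supplies the exponent of our localizing solution.

\begin{lemma}\label{phase}
For each integer $q\geq1$ there is $c_0>0$ with the following property. For
every $\rho>0$ there is a holomorphic polynomial $P$ on $\C^m$ such that
\begin{equation}\label{P}
\begin{array}{ll}
\Re P(x+iy)\geq c_0(|x|/\rho)^{2q}-1&\mbox{if }|y|\leq\rho,\\[3pt]
|P(z)|\leq1&\mbox{if }|z|\leq3\rho.
\end{array}
\end{equation}
\end{lemma}
\begin{proof}
For real $a,b$ we have $\Re(a+ib)^{2q}\geq\frac12a^{2q}-Kb^{2q}$, as one sees
by treating separately the case in which $|b|/|a|$ is small. Take
$P(z)=c\rho^{-2q}\sum_lz_l^{2q}$, with $c>0$ depending only on $q$ and
sufficiently small.
\end{proof}

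Call a function $\cR(\lambda)$ {\em $s$-small\/} if it is $O(\lambda^{-N})$
for every $N$ when $s=\infty$, and $O(\exp(-\delta\lambda^{1/s}))$ for some
$\delta>0$ when $s<\infty$. The Fourier transforms of a bounded family in
$G^s$ with fixed compact support are uniformly $s$-small. From now on a hat
denotes the Fourier transform in $x$ alone, with kernel $e^{-ix\cdot\xi}$. By
a {\em cutoff\/} we mean a non-negative compactly supported $G^s$ function of
$x$ which equals $1$ near~$0$. The next lemma collects some standard facts.

\begin{lemma}\label{standard}
Let $\phi$ be real-analytic and let $u$ be a distribution near the origin with
$Lu\in G^s$. Then $\WF_s(u)\subset\{\tau=0\}$, and $u$ is a smooth function of
$t$ with values in distributions in~$x$. Consider the statement that
$\widehat{\chi_0u}(t,\xi)$ is $s$-small for $\xi$ in a cone about $\xi_0$,
uniformly for $t$ near~$0$. If it holds for one cutoff $\chi_0$, then
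$(0,0;0,\xi_0)\notin\WF_s(u)$. Conversely, if
$(0,0;0,\xi_0)\notin\WF_s(u)$, then it holds for every cutoff with
sufficiently small support.
\end{lemma}
\begin{proof}
The symbol of $L_j$ is $i\tau_j+\xi\cdot\pa_j\phi$. So the inclusion follows
from microlocal elliptic regularity \cite[Theorems 8.3.1 and 8.6.1]{h}. In
particular $\WF(u)$ misses $\{\xi=0\}$, which gives the smoothness in~$t$. The
first implication follows on multiplying by a cutoff in $t$ and transforming
in~$t$. For the converse, $\WF_s(u)$ misses, over a neighborhood of the
origin, all $(\tau,\xi)\neq0$ with $\xi$ in some closed cone about~$\xi_0$.
The full Fourier transform of a localization of $u$ is therefore $s$-small on
that set, and we may invert the transform in~$\tau$.
\end{proof}

Finally, if $v$ is compactly supported in $x$, then
\begin{equation}\label{transport}
\frac{\pa}{\pa t_j}\Big(e^{\eta\cdot\phi(t)}\,\widehat v(t,\eta)\Big)
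=e^{\eta\cdot\phi(t)}\,\widehat{L_jv}(t,\eta).
\end{equation}

\section{Proof of Theorems~\ref{main} and \ref{edge}}\label{proofmain}
We prove the two theorems together. For Theorem~\ref{main}, $S=\R^n$ and the
starting point $t$ of our paths ranges over a neighborhood of the origin. For
Theorem~\ref{edge}, $S=\Gamma\cup\{0\}$, the starting point is always $t=0$,
and $\kappa$ stands for~$\kappa_E$. We may assume that $\phi(0)=0$ and
$|\xi_0|=1$. Fix $\Lambda$ with $2|d\phi|\leq\Lambda$ near the origin.

\subsection*{Sufficiency}
Suppose that $\kappa(r)<\infty$ for all small $r$, and let $u$ be as in
statement~(1), with $L_ju=f_j$. Choose $R$ and $r_0$ so that the hypotheses on
$u$ and $f_j$ hold for $|x|<3R$ and $t\in S_{2r_0}$. For $t\in S_{r_0}$ the
$u(t,\cdot)$ form a bounded family of distributions of some order $k$ near
$\{|x|\leq2R\}$. For Theorem~\ref{main} this follows from
Lemma~\ref{standard} and the Banach--Steinhaus theorem. For
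Theorem~\ref{edge} we take $k=0$, having chosen $R$ and $r_0$ so that $u$ is
bounded.

Take $N$ from Lemma~\ref{loj}, fix $q$ with $2q>N$, and take $c_0$ from
Lemma~\ref{phase}. Put
$$\rho=\Lambda r,\qquad C=\kappa(r)+1+2Q\Lambda.$$
Since $C=O(r^{-N})$, we can fix $r<r_0$ so small that $3\rho<R$ and
\begin{equation}\label{choice}
c_0(R/\rho)^{2q}-1\geq4C+3.
\end{equation}
Let $P$ be the polynomial of Lemma~\ref{phase}. Let $\chi$ be a cutoff
supported in $\{|x|<2R\}$ and equal to $1$ on $\{|x|\leq R\}$. For a parameter
$\mu\geq1$ set
$$F(t,x)=\exp\big(-\mu P(x+i\phi(t))\big),\qquad v=\chi Fu.$$
Since $L_jF=0$,
$$L_jv=\chi Ff_j+(L_j\chi)Fu.$$
All constants below are independent of $\mu$, of the frequency, and of
$t\in S_r$.

For $t\in S_r$ we have $|\phi(t)|\leq\rho$. By (\ref{P}) and (\ref{choice}),
$|F|\leq e^\mu$ everywhere and $|F|\leq e^{-(4C+3)\mu}$ on $\supp L_j\chi$.
Also $|\pa_x^\alpha F|\leq K_\alpha\mu^{|\alpha|}|F|$ on $\supp\chi$.
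Therefore
\begin{equation}\label{crude}
\begin{array}{rcl}
|\widehat v(t,\eta)|&\leq&K(\mu+|\eta|)^ke^{\mu},\\[4pt]
\big|\big((L_j\chi)Fu\big)^{\wedge}(t,\eta)\big|&\leq&
K(\mu+|\eta|)^ke^{-(4C+3)\mu}.
\end{array}
\end{equation}
On a fixed complex neighborhood of $\supp\chi$ the function $F$ is holomorphic
in $x$ and bounded by $e^{K\mu}$. By Cauchy's estimates the functions
$e^{-K\mu}\chi Ff_j$ form a bounded family in $G^s$, so
\begin{equation}\label{data}
|\widehat{\chi Ff_j}(t,\eta)|\leq e^{K\mu}\cR(|\eta|).
\end{equation}
Here and below $\cR$ denotes various $s$-small functions.

By the definition of $\kappa(r)$ there is $\delta\in(0,1)$ such that
$$H(\xi\cdot\phi,S_r;t,\e)<(\kappa(r)+1)\e$$
for all $0<\e<\delta$, all $|\xi-\xi_0|<\delta$, and all starting points with
$|t|<\delta$. Suppose that
\begin{equation}\label{range}
1\leq\mu<\delta\lambda/8,\qquad\lambda/2\leq|\eta|\leq2\lambda,\qquad
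\big|\,\eta/|\eta|-\xi_0\big|<\delta.
\end{equation}
Apply Lemma~\ref{short} with $\xi=\eta/|\eta|$ and $\e=4\mu/|\eta|$. We obtain
a path in $S_r$ from $t$ to a point $t'$, of length at most $K\lambda^n$. On
this path $\eta\cdot(\phi-\phi(t))\leq4C\mu$, and at its end
$\eta\cdot(\phi(t')-\phi(t))\leq-4\mu$. Integrate (\ref{transport}) along it.
(In the case of a wedge, $\widehat v$ is continuous on $S_r$ and is $C^1$ with
bounded gradient away from the vertex, so this is legitimate.) With
(\ref{crude}) and (\ref{data}) we get
\begin{equation}\label{vbound}
\begin{array}{rcl}
|\widehat v(t,\eta)|&\leq&e^{-4\mu}|\widehat v(t',\eta)|
+K\lambda^ne^{4C\mu}\big(\lambda^ke^{-(4C+3)\mu}+e^{K\mu}\cR(\lambda)\big)\\[4pt]
&\leq&K\lambda^{k+n}e^{-3\mu}+e^{K\mu}\cR(\lambda).
\end{array}
\end{equation}

It remains to remove the factor~$F$. Let $\chi_0$ be a cutoff supported in
$\{|x|<\rho\}$, so that $\chi_0u=(\chi_0/F)v$. By the second line of
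(\ref{P}), $|1/F|\leq e^\mu$ for all complex $x$ with $|x|\leq2\rho$. Hence
the Fourier transform of $\chi_0/F$ at $\zeta$ is bounded by
$e^\mu\cR(|\zeta|)$. Let $|\xi|=\lambda$, with $\xi$ in a small cone about
$\xi_0$. There is $c>0$ such that every $\eta$ with $|\eta-\xi|\leq c\lambda$
satisfies the conditions on $\eta$ in (\ref{range}). In the convolution that
gives $\widehat{\chi_0u}(t,\xi)$, use (\ref{vbound}) for these $\eta$ and the
first line of (\ref{crude}) for the others. The result is
\begin{equation}\label{final}
|\widehat{\chi_0u}(t,\xi)|\leq K\lambda^{k+n}e^{-2\mu}+e^{K\mu}\cR(\lambda),
\qquad1\leq\mu<\delta\lambda/8,
\end{equation}
where $K$ and $\cR$ do not depend on~$\mu$.

If $s=\infty$, take $\mu=l\log\lambda$ with $l$ arbitrary. The right side of
(\ref{final}) is then $O(\lambda^{k+n-2l})$. If $s<\infty$, take
$\mu=\delta'\lambda^{1/s}$ with $\delta'>0$ so small that
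$e^{K\mu}\cR(\lambda)$ is still $s$-small. In both cases
$\widehat{\chi_0u}(t,\xi)$ is $s$-small in a cone about $\xi_0$, uniformly in
the starting point. This is statement (1) of Theorem~\ref{edge}. With
Lemma~\ref{standard} it gives statement (1) of Theorem~\ref{main}.

\subsection*{Necessity}
Suppose that $\kappa(r)=\infty$ for some small~$r$. Then there are starting
points $t_\nu\to0$, covectors $\xi_\nu\to\xi_0$, and numbers $\e_\nu\to0$ and
$C_\nu\to\infty$ such that
$$H(\xi_\nu\cdot\phi,S_r;t_\nu,\e_\nu)\geq w_\nu:=C_\nu\e_\nu.$$
Decreasing $C_\nu$ if necessary, we may assume that $w_\nu\to0$. Define
$\lambda_\nu\to\infty$ by
\begin{equation}\label{lambda}
\lambda_\nu\e_\nu=\tfrac14\log\lambda_\nu\quad\mbox{if }s=\infty,\qquad
\lambda_\nu w_\nu=\lambda_\nu^{1/s}\quad\mbox{if }s<\infty.
\end{equation}
Passing to a subsequence, we may assume that $\lambda_{\nu+1}\geq8\lambda_\nu$
and $\frac12\leq|\xi_\nu|\leq2$. Let $\theta_\nu$ be given by
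Lemma~\ref{cutoff}, with the bound (\ref{gevreycutoff}) if $s<\infty$. On
$S_r\times\R^m$ put
$$e_\nu=\exp\big(i\lambda_\nu\xi_\nu\cdot(Z-i\phi(t_\nu))\big),\qquad
a_\nu=\lambda_\nu^{-1/4}e^{-\lambda_\nu\e_\nu},\qquad
u=\sum_\nu a_\nu\theta_\nu e_\nu.$$
Note that $|e_\nu|=\exp(-\lambda_\nu\xi_\nu\cdot(\phi(t)-\phi(t_\nu)))$. By
(\ref{valley}) the $\nu$th term is bounded by $\lambda_\nu^{-1/4}$, so $u$ is
continuous. Moreover $L_j(\theta_\nu e_\nu)=(\pa_j\theta_\nu)e_\nu$, and
$|e_\nu|\leq e^{-\lambda_\nu w_\nu/2}$ on the support of this function.

If $s=\infty$, then $1/w_\nu\leq\lambda_\nu$ for large $\nu$, and we obtain
\begin{equation}\label{smootherror}
|\pa^\alpha L_j(\theta_\nu e_\nu)|\leq
K_\alpha\lambda_\nu^{|\alpha|+1-C_\nu/8}.
\end{equation}
If $s<\infty$, Cauchy's estimates on polydiscs of radius
$\min(c,|\alpha|/\lambda_\nu)$, with $c$ small and fixed, give
$$|\pa^\alpha e_\nu|\leq
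K^{|\alpha|}\max(\lambda_\nu,|\alpha|)^{|\alpha|}|e_\nu|.$$
Writing $p=|\alpha|+1$ and using (\ref{gevreycutoff}), we find
$$|\pa^\alpha L_j(\theta_\nu e_\nu)|\leq
K^p\max(\lambda_\nu,p^s)^p\exp(-\lambda_\nu^{1/s}/2)\leq K^pp^{sp}.$$
Since $\sum a_\nu<\infty$, in both cases $Lu$ satisfies the bounds of class
$G^s$ uniformly.

Now let $\chi_0$ be any cutoff. For $\nu'\neq\nu$ we have
$|\lambda_\nu\xi_\nu-\lambda_{\nu'}\xi_{\nu'}|\geq\lambda_\nu/4$. Therefore
\begin{equation}\label{peak}
\widehat{\chi_0u}(t_\nu,\lambda_\nu\xi_\nu)
=a_\nu\widehat{\chi_0}(0)+O(\cR(\lambda_\nu)).
\end{equation}
By (\ref{lambda}), $a_\nu=\lambda_\nu^{-1/2}$ if $s=\infty$, and
$a_\nu=\exp(-o(\lambda_\nu^{1/s}))$ if $s<\infty$. So the left side of
(\ref{peak}) is not $s$-small. Thus statement (1) fails, directly in the case
of Theorem~\ref{edge} and by Lemma~\ref{standard} in the case of
Theorem~\ref{main}. This completes the proof of both theorems.

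\medskip

The equivalences in Corollary~\ref{hypo} follow from Theorem~\ref{main} and
the inclusion $\WF_s(u)\subset\{\tau=0\}$. If $\phi$ is a polynomial, the
argument of Lemma~\ref{loj} shows that $H$ is a semialgebraic function of all
its arguments, including the coefficients of~$\phi$. The pass condition at
every point is then a first-order formula in those coefficients. Cylindrical
decomposition and quantifier elimination are effective \cite{bpr}, which gives
the last assertion.

\begin{remark}\label{smoothtubes}
For $s=\infty$, analyticity was used only in Lemma~\ref{loj}. So for any
smooth $\phi$ the pass condition is necessary, and it is sufficient provided
that $\kappa(r)=O(r^{-N})$ for some~$N$. When $m=1$,
Theorem~\ref{corankone} removes this proviso.
\end{remark}

\section{Proof of Theorem~\ref{corankone}}
Modifying $\phi$ outside a neighborhood of the origin, we may assume that it
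is defined for all $x\in\R$, with bounded derivatives and with
$|\pa_x\phi|\leq1/10$. For fixed $t$, the image of $Z(\cdot,t)$ is then a
graph of slope at most $1/10$, on which we write $dZ=\pa_xZ\,dx$. The
substitution $(x,Z)\mapsto(-x,-Z)$ exchanges the two signs in statement~(2).

\subsection*{Necessity}
Suppose that (2) fails for the sign $+$ and some~$r$. Then there are
$(x_\nu,t_\nu,\e_\nu)\to0$ and $C_\nu\to\infty$ with
$H(\phi(x_\nu,\cdot),B_r;t_\nu,\e_\nu)\geq C_\nu\e_\nu$. Take $\theta_\nu$
from Lemma~\ref{cutoff}, with $w=C_\nu\e_\nu$, and set
$$\omega_\nu=2-i\,\frac{Z-Z(x_\nu,t_\nu)}{\e_\nu},\qquad
\mu_\nu=\tfrac14\log\frac1{\e_\nu},\qquad
u_\nu=\theta_\nu(t)\exp(-\mu_\nu\sqrt{\omega_\nu}).$$
By (\ref{valley}), $\Re\omega_\nu\geq1-|\Im\omega_\nu|/10$ for
$t\in B_r\cap\supp\theta_\nu$. So the principal square root is smooth there
and $\Re\sqrt{\omega_\nu}\geq\frac12|\omega_\nu|^{1/2}$. In particular
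$|u_\nu|\leq1$. For $t\in B_r\cap\supp d\theta_\nu$ we have
$\Re\omega_\nu\geq C_\nu/2-|\Im\omega_\nu|/10$, so $|\omega_\nu|\geq C_\nu/3$.
It follows that
$$|\pa^\alpha L_ju_\nu|\leq K_\alpha(\mu_\nu/\e_\nu)^{|\alpha|+1}
\e_\nu^{\sqrt{C_\nu}/16}\longrightarrow0.$$
On the other hand,
$$|\pa_xu_\nu(x_\nu,t_\nu)|\geq\tfrac13\mu_\nu\e_\nu^{\sqrt2/4-1}
\longrightarrow\infty.$$

Consider the Fr\'echet space of bounded continuous functions $u$ on
$\R\times B_r$ for which $Lu$ has bounded derivatives of all orders. If (1)
held, this space would be the union over $p$ of the closed, convex, balanced
sets of functions with Lipschitz constant at most $p$ on the ball of radius
$1/p$ about the origin. By Baire's theorem one of these would be a
neighborhood of zero. This is impossible, since the $u_\nu$ form a bounded
sequence in the space.

\subsection*{Sufficiency}
Assume (2), and let $L_ju=f_j$ be smooth. Choose a smooth cutoff $\chi(x)$ and
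$r>0$ so that this holds near $\supp\chi\times\overline{B_r}$. The system
(\ref{L1}) is elliptic where $\xi=0$. Hence $u$ is a smooth function of $t$
with values in distributions in $x$ of some order $k$, and it suffices to
bound all the derivatives $\pa_x^ju$ uniformly near the origin. By (2) and
Lemma~\ref{short} there is $C$ with the following property. For $(x,t,\e)$
near $0$ and for either sign, there is a path in $B_r$ starting at $t$, of
length at most $K\e^{-n}$, on which
\begin{equation}\label{path}
-\e\leq\pm\big(\phi(x,\cdot)-\phi(x,t)\big)\leq C\e,
\end{equation}
with equality on the left at the endpoint. (Stop the path when equality first
occurs.) From now on $(x,t)$ lies in a fixed neighborhood of the origin where
this holds and where $\chi=1$ near~$x$.

Fix $j$, and let $l$ be a large integer. For large $\lambda$ put
$\mu=l\log\lambda$ and $\e=\mu/\lambda$, and define the entire functions
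$$D_\lambda(w)=\frac{\sin\lambda w}{\pi w}\,e^{-\lambda^2w^2/4\mu},\qquad
F_\pm(w)=e^{\mp i\lambda w-\lambda^2w^2/4\mu}.$$
With $w=\e(\alpha+i\beta)$ we have
\begin{equation}\label{gauss}
|F_\pm(w)|=\exp\mu\big(\tfrac14(2\pm\beta)^2-1-\tfrac14\alpha^2\big).
\end{equation}
In particular, there is $K$ depending only on $C$ such that
\begin{equation}\label{gauss2}
|F_\pm(w)|\leq e^{K\mu-\mu\alpha^2/8}\qquad
\mbox{if }|\beta|\leq C+|\alpha|/10.
\end{equation}
The function $D_\lambda/\lambda$ obeys the same bound. By Cauchy's theorem,
the integral of a polynomial times $F_\pm$ over a graph of slope at most
$1/10$ equals its integral over the line $\beta=\mp2$. On that line
$|F_\pm|=e^{-\mu-\mu\alpha^2/4}$, so for each $p\geq0$,
\begin{equation}\label{moments}
\int w^pF_\pm(w)\,dw=O(\lambda^{-l}).
\end{equation}

Now set
$$u_\lambda(x,t)=\int D_\lambda\big(Z(x',t)-Z(x,t)\big)\,
\chi(x')u(x',t)\,dZ(x',t).$$
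We claim that $u_\lambda(\cdot,t)\to\chi u(\cdot,t)$ as distributions. The
kernel is symmetric and the operator commutes with $(\pa_xZ)^{-1}\pa_x$. So it
is enough to prove locally uniform convergence when $\chi u$ is replaced by a
test function. Write the test function as a polynomial in $w=Z(x',t)-Z(x,t)$
with remainder $O(|x'-x|^N)$. By (\ref{gauss2}) the remainder contributes
$O(\lambda e^{K\mu}\e^N)$, which tends to zero if $N$ is large. By
(\ref{moments}), $\int w^pD_\lambda\,dw\to0$ for $p\geq1$. Finally
$\int D_\lambda\,dw\to1$, as one sees on moving the contour to the real axis.
The claim follows.

It therefore suffices to prove that
$\pa_x^j\pa_\lambda u_\lambda=O(\lambda^{-2})$ uniformly in $(x,t)$, when $l$
is large enough. Now $\pa_\lambda D_\lambda$ and its first $j$ derivatives in
$w$ are sums of terms $A(w)F_\pm(w)$, where $A$ is a polynomial of degree at
most $j+1$ with coefficients $O(\lambda^{2j+1})$. So we must estimate $I(t)$,
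where
$$I(t')=\int(AF_\pm)(w)\,\chi(x')u(x',t')\,dZ(x',t'),\qquad
w=Z(x',t')-Z(x,t).$$
An integration by parts in $x'$ gives
\begin{equation}\label{dI}
\frac{\pa I}{\pa t'_p}=\int(AF_\pm)(w)\,\big(\chi f_p+(L_p\chi)u\big)\,
dZ(x',t').
\end{equation}
Let $t'$ run along the path (\ref{path}) with the same sign as~$F_\pm$. Then
$|\beta|\leq C+|\alpha|/10$ throughout, if we take $C\geq1$. There are three
contributions to estimate.

At the endpoint of the path we have $|\pm\beta+1|\leq|\alpha|/10$, so
(\ref{gauss}) gives $|F_\pm|\leq e^{-\mu/2}$. Each derivative in $x'$ costs at
most a factor $K\lambda^2$. Thus $I=O(\lambda^{2j+2k+1-l/2})$ at the endpoint.

On $\supp L_p\chi$ the quantity $|\alpha|\e=|x'-x|$ is bounded below. By
(\ref{gauss2}) the term $(L_p\chi)u$ contributes $O(\lambda^{-N})$ to
(\ref{dI}), for every~$N$.

For the term $\chi f_p$, write it as a polynomial in $Z(x',t')-Z(x,t')$ with
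remainder $O(|x'-x|^N)$. The polynomial is also one in $w$, with bounded
coefficients, so by (\ref{moments}) it contributes $O(\lambda^{2j+1-l})$. By
(\ref{gauss2}) the remainder contributes $O(\lambda^{2j+1}e^{K\mu}\e^N)$,
which is smaller still if $N$ is large.

The path has length $O(\lambda^n)$. Integrating (\ref{dI}) along it, we obtain
$$I(t)=O(\lambda^{2j+2k+n+1-l/2}).$$
This is $O(\lambda^{-2})$ for large $l$, and Theorem~\ref{corankone} is
proved.

\section{An Example}\label{example}
We verify the assertions of Example~\ref{loss}, where
$\phi(t)=(t_1,t_2,t_1^3(1+t_2))$ and $|t|<1/2$.

We first check the pass condition. If $\xi_0''=0$, then
$d(\xi_0\cdot\phi)\neq0$ and one can descend without climbing. Otherwise we
may divide by $|\xi''|$ and change the sign of $t_1$ if necessary, so that
$\xi\cdot\phi$ becomes
$$g=t_1^3(1+t_2)+at_1+bt_2.$$
Fix a small $d>0$. For small $\e$ we find a path from $t$, of length at most
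$2d$, that descends by $\e$ and climbs at most a constant multiple of~$\e$.
The constant will depend only on~$d$. Write
$$g(t_1+\sigma,t_2)-g(t)=\alpha\sigma+3\gamma t_1\sigma^2+\gamma\sigma^3,
\qquad\gamma=1+t_2\in[\tfrac12,\tfrac32].$$

Suppose that $|t_1|^3\geq24\e/d^2$. Choose $\sigma$ with
$|\sigma|=2\e/(dt_1^2)$ and $\alpha\sigma\leq0$. Then
$|\sigma|\leq d|t_1|/12$. On the segment from $t$ to $(t_1+\sigma,t_2)$ the
function $g$ rises by at most $6|t_1|\sigma^2\leq\e$. Meanwhile
$\pa_2g=t_1^3+b$ changes by at least $2t_1^2|\sigma|=4\e/d$. So
$|\pa_2g|\geq2\e/d$ at one end of the segment. Since $g$ is affine in $t_2$,
moving from that end through a distance $d$ in a suitable $t_2$-direction
lowers $g$ by at least~$2\e$.

Suppose instead that $|t_1|^3<24\e/d^2$, and put $\sigma=\e^{1/3}y$. The
increment of $g$ is $\e(\alpha'y+\beta y^2+\gamma y^3)$, where $|\beta|\leq B$
and $B$ depends only on~$d$. If $\alpha'\leq-B-3$, the increment is at most
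$-\e y$ for $0\leq y\leq1$. Otherwise, for $y\leq0$ it is at most
$$\e\big((B+3)|y|+By^2-|y|^3/2\big).$$
This is bounded above by a constant times $\e$, and it is less than $-\e$ at a
value of $y$ depending only on~$B$. The pass condition thus holds everywhere,
and $L$ is hypoelliptic by Corollary~\ref{hypo}.

Now fix $r\in(0,1/2)$. For small $a>0$ take $\xi=(-3a^2,0,1)$ and the starting
point $(a,0)$. Then
$$\xi\cdot\phi(t)-\xi\cdot\phi(a,0)=t_1^3(1+t_2)-3a^2t_1+2a^3.$$
This equals $2a^3$ on the line $t_1=0$. On $B_r\cap\{t_1\geq0\}$ it is at
least $2a^3(1-(1-r)^{-1/2})$, which exceeds $-2ra^3$. So for $\e=2ra^3$ the
height of the pass is at least $\e/r$. Let $a\to0$ and carry out the
construction in the second half of \S\ref{proofmain}, with $s=\infty$ and with
the constant ratio $C_\nu=1/r$. We obtain a continuous function $u$ on
$B_r\times\R^3$. By (\ref{smootherror}), $Lu\in C^N$ whenever $N+1\leq1/(8r)$.
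By (\ref{peak}), in which $a_\nu=\lambda_\nu^{-1/2}$, the function $u$ is not
$C^1$ in any neighborhood of the origin. As $r$ is arbitrary, so is~$N$.

\end{document}
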